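\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\usepackage[hcentering,top=1.4in,total={6in,8.4in}]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator{\tb}{tb}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title{Two-sheeted braided surfaces and finiteness of Lagrangian fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Legendrian link in the standard contact $3$-sphere has only finitely many orientable exact Lagrangian fillings in the $4$-ball up to smooth isotopy, and only finitely many fillings by Lagrangian disks up to Hamiltonian isotopy. The bounds are explicit in terms of a front diagram, and for the unknot they recover the uniqueness theorem of Eliashberg and Polterovich. The main step is the construction of a foliation by holomorphic disks, each of which meets a symplectic pushoff of the filling in at most two points. Finally, we give an algorithm that decides whether a Legendrian knot bounds a Lagrangian disk.
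\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Eliashberg and Polterovich \cite{EP} proved that the standard Legendrian unknot bounds a unique Lagrangian disk in $B^4$. Since then, Floer theory and microlocal sheaves have provided many ways to tell Lagrangian fillings apart, and hence many lower bounds on their number. Upper bounds have been limited to the simplest links, such as the Hopf link \cite{Tho}. For general Legendrians, attention has turned to structural properties such as regularity \cite{EGL}. Breen, Roy, and Wang \cite{BRW} approach the regularity of a Lagrangian disk by making its symplectic pushoff a multisection of a Lefschetz fibration. In this article we find a fibration over which the pushoff of a filling has at most two sheets, and we deduce upper bounds for all Legendrian links.

\subsection{Counting fillings}

Let $\Lambda\subset(S^3,\xi_{\st})$ be an oriented Legendrian link. A \emph{filling} of $\Lambda$ will mean a compact, oriented, embedded, exact Lagrangian surface in $(B^4,\omega_{\st})$ which is conical near its oriented boundary $\Lambda$. Isotopies of fillings fix the boundary. Three known results indicate how many fillings to expect.
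\begin{enumerate}
\item Many positive torus links have infinitely many fillings up to Hamiltonian isotopy, by Casals and Gao \cite{CG}.
\item There is a transverse link bounding infinitely many smoothly distinct complex annuli in $B^4$, by Baykur and Van Horn-Morris \cite{BVHM}.
\item A Legendrian knot can bound as large a finite number of smoothly distinct Lagrangian disks as one likes, by Li and Tange \cite{LT}.
\end{enumerate}
Every filling can be perturbed to a symplectic surface \cite{El95,CGHS}, and then isotoped to a complex curve \cite{BO}. In view of (1)--(3), it is natural to ask the following.

\begin{question}\label{q:main}
Can a Legendrian link have infinitely many smoothly distinct fillings? Can a Legendrian knot bound infinitely many Lagrangian disks up to Hamiltonian isotopy?
\end{question}

We show that the answer to both questions is no. Recall that every Legendrian link is isotopic to one whose front is a \emph{plat}, meaning that all left cusps share one $x$-coordinate and all right cusps share another. For a plat with $m$ left cusps and $c$ crossings, put
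\[
N(m,c)=\big((2m+1)!\big)^{2c}.
\]

\begin{mainthm}[Smooth finiteness]\label{thm:smooth}
Let $\Lambda$ be an oriented Legendrian link represented by a plat with $m$ left cusps and $c$ crossings. The fillings of $\Lambda$ lie in at most $N(m,c)$ smooth isotopy classes.
\end{mainthm}

By (1), smooth isotopy cannot in general be replaced by Hamiltonian isotopy. For disks it can.

\begin{mainthm}[Finiteness of Lagrangian disks]\label{thm:ham}
In the same situation, the fillings of $\Lambda$ all of whose components are disks lie in at most $N(m,c)$ Hamiltonian isotopy classes.
\end{mainthm}

\noindent Since $N(1,0)=1$, this contains the uniqueness theorem of \cite{EP}, which is not used in the proof.

The classes in Theorems \ref{thm:smooth} and \ref{thm:ham} are drawn from an explicit list. Lagrangian sliceness has been characterized in terms of contact surgery \cite{CET}, quasipositivity \cite{MT}, and derivative links \cite{BZ}, but none of these characterizations is a finite search. Our list provides one.

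\begin{mainthm}[Lagrangian sliceness is decidable]\label{thm:algo}
There is an algorithm which takes a front diagram of a Legendrian knot and decides whether the knot bounds a Lagrangian disk in $(B^4,\omega_{\st})$.
\end{mainthm}

There is also a consequence for symplectic fillings of closed contact manifolds.

\begin{corollary}\label{cor:surgery}
Contact $(+1)$-surgery on any Legendrian link in $(S^3,\xi_{\st})$ has only finitely many exact symplectic fillings up to diffeomorphism.
\end{corollary}

\noindent To see this, argue as in \cite{CET}. Attach Weinstein handles to an exact filling so as to cancel the surgery. The result is an exact filling of $(S^3,\xi_{\st})$, so its completion is the standard $\R^4$ \cite[\S 9.4]{MS}. The cocores are Lagrangian disks bounded by the link, and the original filling is their exterior. Now apply Theorem \ref{thm:smooth}.

\subsection{Two sheets suffice}

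Boileau and Orevkov \cite{BO} make a symplectic surface in $B^4$ into a branched cover of a disk. The degree of this cover is at least the braid index of the boundary. Its monodromy is a factorization in a braid group, and (2) shows that infinitely many inequivalent factorizations can occur.

We use a different fibration, whose fibers are disks with boundary in the planes $\{x=\text{const}\}$ of the front diagram. The link then lies on the boundaries of the fibers, so sheets of the surface can enter and leave. The following is stated precisely as Theorem \ref{thm:precise}.

\begin{mainthm}[Two-sheeted position]\label{thm:two}
For every filling $L$ there is such a fibration by symplectic disks over which a symplectic pushoff of $L$ is positively braided, with at most two points in each fiber.
\end{mainthm}

The number two is the dimension of the base. When we stretch the neck along $L$, the fibers break along geodesic polygons in $L$. A $k$-gon accounts for at most $k-1$ intersections with the pushoff, and it occurs in codimension $k-1$. Finiteness then comes down to the fact that the braid group on two strands is abelian.

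The tools have a long history. Filling by holomorphic disks in this setting is due to Gromov \cite{Gr} and Eliashberg \cite{El90}. Stretching a holomorphic foliation along a Lagrangian was used for spheres by Hind \cite{Hi} and for tori by Dimitroglou Rizell, Goodman, and Ivrii \cite{DGI}. The strategy of braiding a symplectic pushoff is taken from \cite{BO,BRW}, although no result of \cite{BRW} is needed. Proposition \ref{prop:disk} is a uniqueness counterpart to an existence theorem of Mark and Tosun \cite{MT}.

\subsection*{Organization}
In \S\ref{sec:setup} we fix a model for the ambient space and define braided surfaces. In \S\ref{sec:foliation} we prove Theorem \ref{thm:two}. Theorem \ref{thm:smooth} is proved in \S\ref{sec:finite} and Theorem \ref{thm:ham} in \S\ref{sec:ham}. The algorithm and some remaining questions are in \S\ref{sec:algo}.

\section{Fillings and braided surfaces}\label{sec:setup}

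\subsection{The ambient space}\label{subsec:model}

We identify fillings with their completions in $\R^4$. A Legendrian isotopy of $\Lambda$ extends to a Hamiltonian isotopy of $\R^4$ which is conical at infinity, so we may move $\Lambda$ freely.

Write $\alpha=dz-y\,dx$ and $\xi=\ker\alpha$. We model the symplectization of $(\R^3,\alpha)$ on $\{r>0\}\subset\R^4_{x,y,r,z}$, with
\[
\lambda=r\,dz-y\,dx,\qquad \omega=d\lambda=dx\wedge dy+dr\wedge dz,\qquad \R^3=\{r=1\}.
\]
A surface is \emph{conical} where it is tangent to the Liouville field $y\partial_y+r\partial_r$. This symplectization is the complement of a closed ray in the standard $\R^4$, and a generic filling misses the ray. After applying the Liouville flow, we may therefore regard a filling as a compact surface in $\{0<r\le1\}$ which is conical near $\Lambda\subset\{r=1\}$.

Put the left cusps of the plat at $x=-1$ and the right cusps at $x=1$. Arrange that the cusps have distinct $y$-coordinates and the crossings have distinct $x$-coordinates. From now on we fix an arbitrary finite collection of fillings. All constants, and all choices made along $\Lambda$, will be the same for every filling in the collection. Since $N(m,c)$ does not depend on these choices, it suffices to prove the bounds for this collection.

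Choose a small $\epsilon>0$ such that the fillings are conical for $r\ge1-2\epsilon$. Let $h(r)\ge0$ vanish for $r\ge1-\epsilon$ and be large for $r\le1-2\epsilon$. Apply the Hamiltonian flow of $h(r)xy$ in the direction which contracts $x$. Afterwards the fillings lie in $\{|x|\le1\}$, and they meet $\{|x|=1\}$ only in short segments of the cones over the cusps. These segments have disjoint projections to the $(x,y)$-plane.

Hence we can choose $\delta>0$ and a compact set $Q\subset\R^2_{x,y}$, whose interior contains the projections of the fillings, with the following properties:
\begin{itemize}
\item the front has no crossings with $|x|\ge1-2\delta$;
\item $Q\cap\{|x|>1-2\delta\}$ consists of $2m$ disjoint \emph{end rectangles}, and the part of $\Lambda$ over each of them is an arc containing one cusp.
\end{itemize}

Finally, choose $M$ so that the fillings lie in $\{|z|<M/4\}$. Let $D$ be the disk with action-angle coordinates $r\in[0,1]$ and $z\in\R/M\Z$, and put
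\[
E=\R^2_{x,y}\times D.
\]
The forms $\lambda$ and $\omega$ are defined on $E$, and $\alpha=\lambda|_{\partial E}$ is a contact form. We view the fillings as surfaces in $E$. The disks $\{(x,y)\}\times D$ will be called \emph{vertical}. The boundary $\partial E$ is foliated by the Lagrangian cylinders
\[
F_x=\{x\}\times\R\times\partial D.
\]

For any small $r_0>0$ there is an area-preserving embedding of $D$ in the strip $\{0<r\le1\}\times\R_z$ which is the identity on $[r_0,1]\times[-M/4,M/4]$. It induces a symplectic embedding of $E$ in the symplectization which fixes our fillings. Thus a smooth or Lagrangian isotopy in $E$ gives one in the original $\R^4$.

\subsection{Symplectic pushoffs}\label{subsec:pushoff}

Parametrize each component of $\Lambda$ by $q\in\R/2\pi\Z$. Choose a strict contactomorphism from a neighborhood of the zero section in $(J^1\Lambda,dZ-P\,dq)$ to a neighborhood of $\Lambda$, given for $|x|\le1-\delta/2$ by
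\begin{equation}\label{eq:chart}
(q,P,Z)\longmapsto\big(x(q),\ y(q)+P/x'(q),\ z(q)+Z\big).
\end{equation}
The Liouville flow extends this to coordinates $(q,r,P,Z)$ near the cone over $\Lambda$ in which $\lambda=r\,dZ-P\,dq$.

Let $L$ be a filling. Regard $(P,Z)$ as the momenta dual to the collar coordinates $(q,r)$ on $L$, and extend this chart to a Weinstein neighborhood of $L$. Our sign convention is that $\omega$ is minus the differential of the tautological form on $T^*L$. By \eqref{eq:chart}, if the neighborhood is thin and $|x|\le1-\delta$, then $F_x$ meets it in $2m$ cotangent fibers over points of $\partial L$.

Choose a $1$-form $\eta$ on $L$ such that $-d\eta$ is a positive area form and $\eta=-r\,dq$ near $\partial L$. For large $K$, the \emph{pushoff} $S_K$ is the graph of $\eta/K$. It is symplectic and is conical near its boundary
\[
T=T_K=\{P=-1/K,\ Z=0\}.
\]
The link $T$ is positively transverse to $\xi$. Its $(x,z)$-projection agrees with the front of $\Lambda$ for $|x|\le1-\delta$. The function $x|_T$ has one nondegenerate critical point near each cusp and no others.

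\subsection{Braided surfaces}

Let $\cG$ be the identity component of the group of compactly supported diffeomorphisms of $E$ whose restriction to $\partial E$ preserves $x$ and $z$. A \emph{lift} is a link $\Psi(T)$ with $\Psi\in\cG$. Equivalently, a lift is obtained from $T$ by changing the function $y|_T$ without changing the order of its values at any double point of the $(x,z)$-projection. In particular, the lifts form a convex set.

The next definition adapts Rudolph's braided surfaces \cite{Ru} to allow boundary in $\R^2\times\partial D$.

\begin{definition}\label{def:braided}
A \textbf{braided surface} is a compact, oriented, properly embedded surface $\Sigma\subset E$ whose oriented boundary is a lift, and whose projection to $\R^2$ is an orientation-preserving local diffeomorphism away from finitely many interior \textbf{branch points}. At a branch point, $\Sigma$ is tangent to the vertical disk with the same orientation, and the projection is $\zeta\mapsto\zeta^2+O(|\zeta|^3)$ in suitable oriented coordinates. We call $\Sigma$ \textbf{two-sheeted} if
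\begin{enumerate}
\item each vertical disk meets $\Sigma$ in at most two points, counting branch points twice;
\item the part of $\Sigma$ in $\{|x|\ge1-\delta\}$ consists of one disk over each end rectangle, and each of these projects diffeomorphically onto its image.
\end{enumerate}
\end{definition}

We can now state Theorem \ref{thm:two} precisely.

\begin{theorem}\label{thm:precise}
Let $L$ be a filling. For every sufficiently large $K$ there is $\Psi\in\cG$ such that $\Psi(S_K)$ is a two-sheeted braided surface, and $\omega$ is positive on the preimage under $\Psi$ of every vertical disk.
\end{theorem}

\section{Foliations by holomorphic disks}\label{sec:foliation}

\subsection{The foliation}

Call an almost complex structure $J$ on $E$ \emph{admissible} if it is tamed by $\omega$, preserves $\xi$ along $\partial E$, and makes the vertical disks over $\R^2\setminus\operatorname{int}Q$ holomorphic. The tame complex structures preserving one symplectic plane, or two positively transverse symplectic planes, form a nonempty contractible set. We use this fact whenever we extend almost complex structures. In particular, every admissible $J$ is connected through admissible structures to one for which all vertical disks are holomorphic.

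A \emph{leaf} is a $J$-holomorphic disk whose boundary lies in some $F_x$ and winds once around the $z$-circle. The following is a version of the standard filling theorem \cite{Gr,El90}; see \cite{GZ} for a detailed account of the method.

\begin{proposition}\label{prop:foliation}
Let $J$ be admissible. The boundary of each leaf is a graph $y=f(z)$ in $F_x$, and the leaves are the fibers of a submersion $\pi=(x,\tau)\colon E\to\R^2$, where $\tau$ is the mean value of $f$. There is $\Psi\in\cG$ taking each leaf $\pi^{-1}(x,\tau)$ to the vertical disk over $(x,\tau)$.
\end{proposition}

\begin{proof}
The boundary of $E$ is strictly $J$-convex. By the maximum principle and the Hopf lemma, the interior of a leaf misses $\partial E$, and its boundary is positively transverse to $\xi$. Since $\alpha|_{F_x}=dz$, the boundary is a graph over the $z$-circle. It is transversely isotopic to the boundary of a vertical disk, so the adjunction formula shows that the leaf is embedded. Its normal Maslov index is $0$.

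By automatic transversality \cite{HLS}, the leaves near a given one form a $1$-parameter family for fixed $x$, and a $2$-parameter family when $x$ varies. A nonzero tangent vector to the latter is a normal vector field solving a linear Cauchy--Riemann equation. If $x$ is fixed to first order, this field has no zeros, because the normal Maslov index is $0$. Otherwise it is nowhere tangent to $F_x$ along the boundary. It then has winding number $0$, and again it has no zeros. Thus the nearby leaves foliate a neighborhood of the given one.

Two leaves with different values of $x$ are homotopic to disjoint vertical disks through disks with disjoint boundaries. By positivity of intersections they are disjoint. Suppose that two leaves $u$ and $v$ with the same $x$ meet. Near the intersection, $v$ must lie in the hypersurface swept out by the leaves close to $u$ with that value of $x$. A holomorphic curve in this hypersurface is tangent to its complex tangencies, so $v=u$.

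In particular, every leaf is vertical or lies in $Q\times D$. Each leaf has area $M$, which is the least positive area of a disk with boundary on $F_x$, and $\omega$ is exact. So there is no bubbling. By Gromov compactness the union of the leaves is closed. It is also open and nonempty, so the leaves foliate $E$. Their boundaries foliate each $F_x$ by graphs. Hence $(x,\tau)$ are global coordinates on the leaf space, and $\partial_y\tau>0$ on $\partial E$.

Finally, take a path $J_t$ of admissible structures from one with vertical leaves to $J$. It gives a smooth family of submersions $\pi_t$. Choose compactly supported vector fields $X_t$ with $d\pi_t(X_t)=-\partial_t\pi_t$ which are multiples of $\partial_y$ on $\partial E$. Let $\Psi$ be the inverse of their time-one map.
\end{proof}

\subsection{Stretching the neck}

Give $L$ a hyperbolic metric $g$ for which each boundary circle has constant positive geodesic curvature. Thus each component is a metric disk or a metric neighborhood of a convex core, and its universal cover is a strictly convex subset of the hyperbolic plane. Rescaling Fermi coordinates, we may assume that near each boundary circle
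\[
g=\kappa^{-2}dr^2+f(r)^2dq^2,\qquad f'(1)=f(1),
\]
where $\kappa$ is the geodesic curvature.

On the complement of the zero section in $T^*L$, let $J_g$ send the horizontal lift of a vector $w$ at the covector $p$ to the vertical vector $|p|\,w^\flat$. This is the usual cylindrical almost complex structure on the symplectization of the unit cotangent bundle. Over $\partial L$, the horizontal lift of $\partial_q$ equals
\[
\partial_q+\frac{f'(1)}{f(1)}P\,\partial_Z=\partial_q+P\,\partial_Z
\]
modulo $\partial_P$, and $\partial_q^\flat$ is a multiple of $dq$. Therefore $J_g$ preserves $\xi=\ker(dZ-P\,dq)$.

Choose a tame almost complex structure $J_0$ on $T^*L$ which equals $J_g$ outside a compact set, preserves $\xi$ over $\partial L$, and makes the graph of $\eta$ holomorphic. Fix a thin disk bundle $V\subset\operatorname{int}Q\times D$ around $L$. Let $J$ be an almost complex structure on $E\setminus L$ which equals $J_g$ on $V\setminus L$ and satisfies the admissibility conditions.

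For large $K$, define $J_K$ to be $J$ outside $V$, and the image of $J_0$ under $p\mapsto p/K$ inside $V$. This scaling preserves $J_g$ and $\xi$. So $J_K$ is admissible and $S_K$ is $J_K$-holomorphic. Letting $K\to\infty$ stretches the neck around $L$.

Consider a sequence of $J_K$-leaves $u_K$ with $K\to\infty$, with boundary on $F_{x_K}$, and with $|x_K|\le1-\delta$. We discard leaves outside $Q\times D$, which miss $V$. The boundary conditions are cylindrical in the neck, and after passing to a subsequence they converge smoothly to some $F_x$. The Reeb orbits and chords are lifts of geodesics, and they are nondegenerate because $g$ is hyperbolic. The leaves have area $M$ and stay in a fixed compact set.

We may therefore extend all the data slightly beyond $\partial E$ and apply SFT compactness with Lagrangian boundary conditions; see \cite[\S\S 10, 11.3]{BEHWZ} and \cite{Ab}. A subsequence converges to a holomorphic building whose glued domain is a disk. Its top level consists of punctured $J$-holomorphic curves in $E\setminus L$. Remove the top level, and call each connected component of what remains a \emph{cluster}. A cluster glues to a map into $T^*L$ with boundary on cotangent fibers and with only positive punctures.

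\begin{lemma}\label{lem:polygons}
The building has no nodes. Each top-level component is a disk with boundary punctures only. Each cluster is a disk with $k\ge2$ boundary punctures, and its chords form a closed geodesic $k$-gon in the universal cover of $L$, with vertices on the boundary.
\end{lemma}

\begin{proof}
The area of a subbuilding is the total $\omega$-area of its top-level components. A node would cut the building into two subbuildings, each containing a nonconstant component by stability. Following positive punctures upward, each contains a nonconstant top-level component and so has positive area. Each represents a sphere or a disk with boundary on $F_x$, so its area lies in $M\Z$. This is impossible, since the total area is $M$.

A top-level component without boundary compactifies to a surface bounded by closed curves in $L$. Since $L$ is exact, it has area zero. So there are no such components.

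Suppose a top-level component has an interior puncture. The corresponding circle in the glued domain bounds a disk which misses the boundary. This disk contains no top-level component, so it gives a null-homotopy of a closed geodesic in $L$, which is impossible.

Thus the top-level components and the clusters are obtained by cutting a disk along disjoint arcs. In particular, the chords of a cluster form a null-homotopic polygon. We cannot have $k=1$, since no nonconstant geodesic loop is null-homotopic.
\end{proof}

\begin{lemma}\label{lem:codim}
For a generic choice of $J$, the following holds for every building arising as above. If its clusters have $k_1,\dots,k_s$ punctures, then
\[
\sum_{j=1}^s(k_j-1)\le2.
\]
\end{lemma}

\begin{proof}
We may assume $s\ge1$. Write $\ind$ for the expected dimension of a moduli space of unparametrized curves with $x$ fixed. This is additive over the components of a building, and $\ind(u_K)=1$.

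In the cotangent bundle of an $n$-manifold, a disk with boundary on fibers and with $k$ positive punctures, at geodesic chords of Morse indices $\mu_1,\dots,\mu_k$, has index
\[
n-3+\sum_{i=1}^k(\mu_i+1).
\]
This is the usual dimension formula \cite[Appendix A]{EL}, in which such a chord has degree $\mu_i+n-2$. For example, in $T^*\R^n=\C^n$ the solutions on a fixed domain differ by translations in the fiber, and the domain has $k-3$ moduli. In our case $n=2$ and there are no conjugate points, so the $j$th cluster has index $k_j-1$. The top-level components $C_1,\dots,C_\ell$ therefore satisfy
\begin{equation}\label{eq:index}
\sum_{i=1}^{\ell}\ind(C_i)=1-\sum_{j=1}^s(k_j-1).
\end{equation}

By $J$-convexity, the interior of each $C_i$ misses $\partial E$, and $z$ is strictly increasing along its boundary arcs. Altogether these arcs go once around the $z$-circle, so they are embedded and pairwise disjoint. Each arc begins and ends at points of $\Lambda$, and the monotonicity of $z$ forces it to leave $V$. Near a point of such an arc just outside $V$, the curve $C_i$ is embedded and misses the other components. Hence each $C_i$ has an injective interior point, lying on no other component, in the open set $\operatorname{int}(Q\times D)\setminus V$.

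We are free to perturb $J$ in this open set. By the standard transversality argument \cite[Chapter 3]{MS}, for generic $J$ the tuples $(x,C_1,\dots,C_\ell)$ having such injective points form manifolds of dimension $1+\sum_i\ind(C_i)$. This holds simultaneously for the countably many choices of chords and homotopy classes. Our tuple exists, so this dimension is nonnegative. The lemma now follows from \eqref{eq:index}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:precise}}

Fix $J$ as in Lemma \ref{lem:codim}. For $|x|\le1-\delta$ the link $T$ is transverse to $F_x$. So at a point of $T\cap F_x$, the tangent planes to $S_K$ and to the leaf are distinct complex lines. We count such a boundary intersection once, and we count interior intersections with their positive multiplicities.

\begin{lemma}\label{lem:count}
For all large $K$, each $J_K$-leaf with $|x|\le1-\delta$ has at most two intersections with $S_K$.
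\end{lemma}

\begin{proof}
Otherwise there is a sequence of leaves $u_K$ with at least three intersections, converging to a building. At each boundary intersection, push $u_K$ slightly in the direction $\pm\partial_y$ which turns that point into a positive interior intersection. The boundary of the perturbed disk is still a graph over $z$ in $F_{x_K}$, and its algebraic intersection number with $S_K$ is at least $3$.

For large $K$, cut the domain of $u_K$ into pieces approximating the truncated top-level components, and one disk for each cluster. The pieces of the first kind stay a fixed distance from $L$, so they miss $S_K$. Let $\Pi$ be the disk of a cluster with $k$ punctures. By Lemma \ref{lem:codim}, $k$ is $2$ or $3$, and it suffices to prove that
\begin{equation}\label{eq:winding}
|u_K(\Pi)\cdot S_K|\le k-1.
\end{equation}

Lift $u_K|_\Pi$ to the cotangent bundle of the universal cover of $L$. Up to sign, the intersection number in \eqref{eq:winding} is the winding number of the covector $p-\eta/K$ along $\partial\Pi$. The boundary $\partial\Pi$ consists of $k$ arcs close to the chords, alternating with $k$ arcs in the fibers over the vertices.

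Along an arc of the first kind, the direction of the covector is close to that of the velocity of the geodesic, up to one overall sign. Along an arc in a fiber, $Z=z-z(q)$ is strictly increasing. Since $\eta$ has no $dr$-component there, the direction of $p-\eta/K$ crosses the tangent line of $\partial L$ only once. So it passes from the incoming direction to the outgoing direction by a left or right turn through less than $2\pi$.

If $k=2$, the polygon is a geodesic segment traversed in both directions. If $k=3$, it is an embedded triangle, by strict convexity of the boundary, and we may choose the orientation of the plane so that it runs counterclockwise. In both cases the winding number is $1$ if all turns are to the left, and each right turn lowers it by $1$. So it lies between $1-k$ and $1$, which proves \eqref{eq:winding}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:precise}]
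Take $K$ as in Lemma \ref{lem:count}, and let $\pi$ and $\Psi$ be given by Proposition \ref{prop:foliation} for $J_K$. The leaves are holomorphic, hence symplectic.

Where $S_K$ is transverse to the leaves, $\pi|_{S_K}$ is an orientation-preserving local diffeomorphism. No component of $S_K$ lies in a leaf, since $x$ is nonconstant on each component of $T$. By the similarity principle, at an interior tangency of multiplicity $d$ the map $\pi|_{S_K}$ has the form $\zeta^d+O(|\zeta|^{d+1})$. Over $\{|x|\le1-\delta\}$, Lemma \ref{lem:count} shows that $d=2$ and that condition (1) of Definition \ref{def:braided} holds.

It remains to consider an end rectangle. For $(x,\tau)\notin\pi(T)$, let $n(x,\tau)\ge0$ be the intersection number of the leaf with $S_K$. It vanishes on the top and bottom of the rectangle, where the leaves are vertical disks missing $V$. A segment $\{x=\text{const}\}$ in the rectangle meets $\pi(T)$ at most twice. Hence $n\le1$ on the rectangle, and $n=0$ beyond the critical value of $x|_T$. In particular, there is no interior tangency.

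A boundary tangency could occur only at the critical point of $x|_T$. That critical point is nondegenerate, so the quadratic term of $\pi|_{S_K}$ would be nonzero there. It would be complex quadratic by the Cauchy--Riemann equation. The map $\zeta^2$ on a half-disk covers every direction, so $\pi(S_K)$ would contain points beyond the critical value of $x|_T$. This contradicts $n=0$ there. Thus the part of $S_K$ over the rectangle maps diffeomorphically onto the region bounded by $\pi(T)$, which is condition (2).
\end{proof}

\section{Finiteness of two-sheeted surfaces}\label{sec:finite}

\subsection{Monotone tangles}

We call $y$ the \emph{height}. Let $\Sigma$ be a braided surface. An \emph{event} is a value of $x$ in $(-1+\delta,1-\delta)$ at which the front has a crossing or $\Sigma$ has a branch point.

For any other $x$ in this interval, the slice $\Sigma_x\subset\R\times D$ is a \emph{monotone tangle}. This means a union of $m$ disjoint properly embedded arcs on which the height has no critical points. Each arc rises from an \emph{entrance} to an \emph{exit}. The $2m$ endpoints have distinct $z$-coordinates, prescribed by the front. The orientation of $\Lambda$ determines which are entrances. Their heights are not prescribed.

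Extend each arc along $\R\times\partial D$, straight down from its entrance and straight up from its exit. The result is a path in the configuration space of $m$ points in $D$, from the set of entrances to the set of exits. We call its homotopy class the \emph{braid} of the tangle.

\begin{lemma}\label{lem:tangles}
Fix the $z$-coordinates of the entrances and exits. The space of monotone tangles with a given braid is connected and simply connected.
\end{lemma}

\begin{proof}
The lines $\R\times\{z\}$ through the endpoints are disjoint. In any compact family of tangles we can therefore slide all entrances down to one common height and all exits up to another, dragging the ends of the arcs along these lines. The arcs remain monotone. So the space of monotone tangles is weakly equivalent to a space of paths with fixed endpoints in the configuration space of the disk. That configuration space is aspherical.
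\end{proof}

\begin{lemma}\label{lem:twostrand}
Suppose that a monotone tangle has endpoints of distinct heights and meets each level $\{y\}\times D$ in at most two points. Then it is determined, up to level-preserving isotopy, by its endpoints and its braid.
\end{lemma}

\begin{proof}
The braid determines which entrance is joined to which exit, and hence the interval of heights occupied by each arc. Near the height of an endpoint there is at most one other arc, and we move it to the center of $D$. Between consecutive endpoint heights we then have a braid on at most two strands, with prescribed ends. On one strand such a braid is unique. On two strands it is determined by the angle through which the difference of the two points turns.

Two given arcs coexist over at most one of these intervals, since no third arc can begin or end where they overlap. A full twist inserted there changes the total turning angle of that pair in the extended braid by $2\pi$, and it does not change the angle of any other pair. So the braid determines all the twisting.
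\end{proof}

\subsection{Combinatorial types}

Let $\Sigma$ be two-sheeted. Condition (1) of Definition \ref{def:braided} includes boundary points, so it persists under small isotopies through braided surfaces. By such an isotopy we arrange the following:
\begin{itemize}
\item $\Sigma$ is exactly quadratic near its branch points;
\item each event comes from a single crossing or a single branch point;
\item at each event the $2m$ boundary points, and the branch point if there is one, have distinct heights.
\end{itemize}
The \emph{type} of $\Sigma$ records the order of the events and, at each event, the order of these heights.

\begin{proposition}\label{prop:type}
Two-sheeted braided surfaces of the same type are isotopic through braided surfaces.
\end{proposition}

\begin{proof}
Let the surfaces be $\Sigma$ and $\Sigma'$. We first make their events coincide. To do so, reparametrize $x$ between consecutive crossings, and restore the $z$-coordinates of the boundary by isotopies of $D$ depending on $x$. Next, an isotopy of $\R^2$ preserving $x$ makes the projections of their boundaries and branch points agree in a thin strip around each event.

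The same can be done over $\{|x|\ge1-\delta\}$. There the two surfaces are then graphs of maps to $D$ with the same boundary values. Linear interpolation makes them equal.

We now proceed from left to right. Suppose that $\Sigma=\Sigma'$ on $\{x\le a\}$, and let $e$ be the next event. The braid of a slice varies continuously between events. So for small $\epsilon>0$, the slices $\Sigma_{e-\epsilon}$ and $\Sigma'_{e-\epsilon}$ have the same braid. They also have the same endpoints. By Lemma \ref{lem:twostrand}, we may make them equal by an isotopy preserving each vertical disk.

Over the strip $[e-\epsilon,e+\epsilon]\times\R$ the boundary heights remain distinct. If $e$ is a crossing, both surfaces are thus traces of isotopies of the same tangle, with the same motion of its endpoints and no change in the order of their heights. They agree over the strip after a further isotopy preserving each vertical disk.

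If $e$ is a branch point, the same argument applies outside one rectangle around the branch value. Over this rectangle both surfaces are ordinary braided surfaces of degree two with one positive branch point, and they agree along its left, top, and bottom sides. Such a surface is determined by the positive half twist it inserts \cite{Ru}. The braid group on two strands contains only one positive half twist. So again we may make the surfaces agree over the strip.

Over $[a,e-\epsilon]$ we now have two paths of monotone tangles with the same ends. By Lemma \ref{lem:tangles} they are homotopic relative to their ends. A smooth homotopy is an isotopy through braided surfaces, which need not be two-sheeted. Hence we may assume $\Sigma=\Sigma'$ on $\{x\le e+\epsilon\}$. After the last event, one more application of Lemma \ref{lem:tangles} finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:smooth}}\label{subsec:smoothproof}

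Choose $K$ so large that Theorem \ref{thm:precise} applies to every filling in our collection. Each filling $L$ then gives a pushoff $S=S_K$, a diffeomorphism $\Psi$, and a two-sheeted surface $\Psi(S)$.

We first count types. The function $x$ exhibits $\Psi(S)$ as $m$ disks with one band attached for each branch point. So the number of branch points is $b=m-\chi(L)$. Since $\chi(L)=-\tb(\Lambda)$ \cite{Ch}, this number is the writhe of the plat, and $b\le c$.

There are $\binom{b+c}{b}\le4^c$ orders for the events. At each event there are at most $(2m)!$ orders for the boundary heights, and there are at most $2m-1$ positions for the height of a branch point. So the number of types is at most
\[
4^c\,(2m-1)^c\,\big((2m)!\big)^{2c}\le N(m,c).
\]

Suppose that $L$ and $L'$ give the same type. By Proposition \ref{prop:type}, there is a path $\Sigma_t$ of braided surfaces from $\Psi(S)$ to $\Psi'(S')$. Choose a path $\Psi_t$ in $\cG$ from $\Psi$ to $\Psi'$. The lifts form a convex set, so by isotopy extension we can deform this path, fixing its ends, until $\Psi_t(T)=\partial\Sigma_t$ for all $t$. Then
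\begin{equation}\label{eq:St}
S_t=\Psi_t^{-1}(\Sigma_t)
\end{equation}
is an isotopy from $S$ to $S'$ with fixed boundary $T$.

The linear isotopies from $L$ to $S$ and from $L'$ to $S'$ agree near $\partial E$. It follows that $L$ and $L'$ are smoothly isotopic relative to $\Lambda$ in $E$. By \S\ref{subsec:model}, they are isotopic as fillings. \qed

\section{From braided isotopy to Hamiltonian isotopy}\label{sec:ham}

\subsection{Deforming the symplectic form}

Let $\widehat E=E\cup([1,\infty)\times\partial E)$ be the completion of $E$, with $\lambda=r\alpha$ on the end. It is symplectomorphic to the standard $\R^4$. If $C\subset E$ is conical near its boundary, write $\widehat C$ for its completion.

A \emph{tame deformation} is a path of symplectic forms $\Omega_t=\omega+d\gamma_t$ on $E$, for $t\in[0,1]$, such that $\gamma_0=0$, the $\gamma_t$ are supported in a fixed compact set, and $\Omega_t|_\xi>0$. The next lemma is a relative form of the familiar passage from weak to strong fillings \cite{El91}.

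\begin{lemma}\label{lem:moser}
Let $\Omega_t$ be a tame deformation.
\begin{enumerate}
\item Suppose $\Omega_1=\omega$. Let $C_t$ be an isotopy of properly embedded surfaces, with $C_0$ and $C_1$ conical near $\partial E$. Assume either that every $C_t$ is $\Omega_t$-symplectic with boundary $T$, or that every $C_t$ is a union of $\Omega_t$-Lagrangian disks with boundary $\Lambda$. Then a compactly supported Hamiltonian isotopy of $\widehat E$ takes $\widehat C_0$ to $\widehat C_1$.
\item If $T$ bounds an $\Omega_1$-symplectic disk, then it bounds an $\omega$-symplectic disk which is conical near $\partial E$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), choose a compactly supported isotopy $\phi_t$ of $E$, fixing $\partial E$, with $\phi_t(C_0)=C_t$. By uniqueness of collars we may take $\phi_1$ to be the identity near $\partial E$. Pulling back by $\phi_t$, we may assume that $C_t=C_0$ and $\Omega_1=\phi_1^*\omega$.

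Use the Liouville collar $(1-\epsilon,1]\times\partial E$. We have $H^1_c(\partial E)=0$, and closed $1$-forms on disks are exact. Changing the $\gamma_t$ by exact forms, we can therefore arrange the following:
\begin{itemize}
\item $\gamma_0$ and $\gamma_1$ vanish near $\partial E$;
\item $\gamma_t(\partial_r)=0$ on the collar;
\item $\gamma_t|_{C_0}=0$ in the Lagrangian case.
\end{itemize}
Let $\beta_t$ be the $r$-invariant extension of $\gamma_t|_{\partial E}$. Then $\gamma_t-\beta_t=O(1-r)$.

The forms $\Omega_t$ and $\omega+d\beta_t$ have the same restriction to $\partial E$. Along $\partial E$ the square of the latter is $2\,dr\wedge\alpha\wedge\Omega_t$, which is positive because $\Omega_t|_\xi>0$. Among $2$-forms with a fixed restriction to a hyperplane, the square is an affine function. So all convex combinations of the two forms are nondegenerate near $\partial E$. In the symplectic case they are also positive on $C_0$, since $\alpha|_T>0$.

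Replace $\gamma_t$ on the collar by $\beta_t+\chi(r)(\gamma_t-\beta_t)$. Here $\chi$ falls from $1$ to $0$ very near $r=1$, with $(1-r)\chi'$ uniformly small. The term containing $\chi'$ is then uniformly small. So the new forms are symplectic, and $C_0$ is still symplectic or Lagrangian. Near $\partial E$ the new forms equal $d(r\alpha+\beta_t)$.

Extend them over $r\ge1$ by $d(r\alpha+\psi(r)\beta_t)$, where $\psi$ falls from $1$ to $0$ with small derivative in a range where $r$ is large. The square of this form is
\[
2\,dr\wedge(\alpha+\psi'\beta_t)\wedge(r\,d\alpha+\psi\,d\beta_t)>0.
\]
The form is positive on the cone over $T$. In the Lagrangian case it vanishes on the cone over $\Lambda$.

We have obtained a path of symplectic forms on $\widehat E$ from $\omega$ to $\phi_1^*\omega$, which differ from $\omega$ by differentials of compactly supported $1$-forms. The surface $\widehat C_0$ is symplectic, or Lagrangian, for all of them. Moser's argument gives a compactly supported isotopy of $\widehat C_0$, through $\omega$-symplectic or $\omega$-Lagrangian surfaces, to the image of $\widehat C_1$ under a compactly supported symplectomorphism.

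This isotopy of surfaces is induced by a compactly supported Hamiltonian isotopy. In the Lagrangian case this uses $H^1_c(\R^2)=0$. By Gromov's theorem, the compactly supported symplectomorphism group of $\R^4$ is contractible \cite{Gr}, \cite[\S 9.5]{MS}. This proves (1).

For (2), first make the disk conical by pulling back under an isotopy fixing $\partial E$. Extend the forms over $\widehat E$ as above, so that the completed disk is symplectic at $t=1$. Apply Moser's argument, and then use the Liouville flow to bring the nonconical part of the disk into $E$.
\end{proof}

\begin{proposition}\label{prop:symp}
If fillings $L$ and $L'$ give the same type, then their completed pushoffs $\widehat S$ and $\widehat S'$ are related by a compactly supported Hamiltonian isotopy of $\widehat E$.
\end{proposition}

\begin{proof}
We use Thurston's construction \cite{Thu}. Let $\Psi_t$, $\Sigma_t$, and $S_t$ be as in \eqref{eq:St}. Choose a square $Q'\subset\R^2$ such that $Q'\times D$ contains all these surfaces and the supports of all the $\Psi_t$.

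For $A>0$, choose a compactly supported $2$-form $\sigma$ on $\R^2$ such that
\[
\sigma=A\,dx\wedge dy\ \text{ on }Q',\qquad dx\wedge dy+\sigma>0,\qquad \int\sigma=0.
\]
We also write $\sigma$ for its pullback to $E$. It has a compactly supported primitive.

Over $Q'$, the form $\Psi_t^*\sigma$ is positive on $\xi$. Indeed, $\xi$ is spanned by $\partial_x+y\partial_z$ and $\partial_y$, and $\Psi_t|_{\partial E}$ preserves $x$ and is increasing in $y$. The form $\Psi_t^*\sigma$ is also positive on $S_t$, except at the branch points, where $S_t$ is positively tangent to a fiber.

Now take a compact family of closed $2$-forms which are positive on the $\Psi_t$-preimages of the vertical disks and equal $\omega$ outside $Q'\times D$. If $A$ is large, adding $\Psi_t^*\sigma$ makes all of them symplectic, positive on $\xi$, and positive on $S_t$. This applies to $\Psi_t^*\omega$. By Theorem \ref{thm:precise}, it also applies at $t=0$ to the convex combinations of $\omega$ and $\Psi^*\omega$, and likewise at $t=1$.

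Consider the path
\[
\omega\ \rightsquigarrow\ \omega+\Psi^*\sigma\ \rightsquigarrow\ \Psi^*(\omega+\sigma)\ \rightsquigarrow\ \Psi'^*(\omega+\sigma)\ \rightsquigarrow\ \omega+\Psi'^*\sigma\ \rightsquigarrow\ \omega .
\]
The middle segment is $\Psi_t^*(\omega+\sigma)$ and the others are linear. The three inner segments were treated above. On the first segment, the forms are symplectic because $\omega\wedge\Psi^*\sigma>0$ over $Q'$ and $dx\wedge dy+\sigma>0$ elsewhere. They are positive on $\xi$ and on $S$ because the two endpoints are. The last segment is the same. So this is a tame deformation to which Lemma \ref{lem:moser}(1) applies.
\end{proof}

\subsection{Recovering a disk from its pushoff}

Suppose now that all components of our fillings are disks. We make a particular choice of $\eta$. Identify each component with the unit disk, with polar coordinates $(\rho,q)$ and with $\rho=r$ near the boundary. Put
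\[
\eta=-a(\rho)\,dq .
\]
Here $a'>0$ for $\rho>0$, $a\le\rho$, $a$ is a multiple of $\rho^2$ near $0$, and $a=\rho$ near $1$.

Write covectors as $p=\eta+v$, with $v\in\R^2$ in Cartesian components, and let $U=\{|v|<2\}$. For large $K$, the Weinstein chart composed with $p\mapsto p/K$ is an embedding $j\colon U\to E$. It preserves $\omega$ up to a constant factor, which we suppress. If $e_q$ denotes the unit angular covector, then in this chart
\[
S=\{v=0\},\qquad L=\{v=(a(\rho)/\rho)\,e_q\}.
\]
Over the boundary, the components of $v$ in the polar frame are $(Z,P+1)$. The coordinate $v$ is constant along the Liouville flow in the collar. Along the boundary of each disk $\{v=\text{const}\}$ we have $dZ-P\,dq=dq$.

\begin{proposition}\label{prop:disk}
If $\widehat S$ and $\widehat S'$ are related by a compactly supported Hamiltonian isotopy of $\widehat E$, then so are $\widehat L$ and $\widehat L'$.
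\end{proposition}

\begin{proof}
We describe the construction for one disk and perform it on all components at once.

Extend the charts $j$ and $j'$ conically. Move $L'$ and $j'$ by the given isotopy, so that $\widehat S'=\widehat S$. After applying the Liouville flow, the two charts are equal and conical on a neighborhood of $\{r\ge1\}$. This rescaling replaces $a(\rho)$ by $a(R\rho)/R$ for some large $R$, where $a$ is extended by $a(\rho)=\rho$ for $\rho\geq1$. The new function has the same properties as before.

The germ of $j^{-1}\circ j'$ along $\{v=0\}$ is symplectic, preserves this disk, and is the identity near its boundary. The group of area-preserving diffeomorphisms of a disk relative to its boundary is connected, and $\pi_2(\mathrm{SL}_2(\R))=0$. By the symplectic neighborhood theorem, this germ is therefore isotopic to the identity through germs of the same kind. The isotopy is Hamiltonian and can be cut off. So we may assume that $j=j'$ on $\{|v|\le\epsilon\}$ for some $\epsilon\in(0,1)$.

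We now inflate along $S$. Choose a nondecreasing function $\mu(k)$ which is a positive multiple of $k^2$ near $0$, and is a constant greater than $1$ for $k\ge\epsilon$. Put
\[
\Theta=-d\big(\mu(|v|)\,d\arg v\big).
\]
This form is the same in both charts and extends by zero to $E$. It is pulled back from the $v$-plane, and it is nonnegative with respect to the coorientation of the symplectic disks $\{v=\text{const}\}$. Hence $\omega+s\Theta$ is symplectic for all $s\ge0$.

The group $H^2_c(E)\cong\R$ is detected by integration over $\R^2\times\{r=0\}$. The intersection number of this plane with $S$ is zero, because $T$ does not wind around the $z$-circle. So $\Theta$ has a compactly supported primitive.

On a surface $\{v=k(\rho)e_q\}$, the form $\omega+s\Theta$ restricts to
\[
d\big((a(\rho)-k\rho-s\mu(k))\,dq\big).
\]
For $s\in[0,1]$ and $\rho>0$, let $k_s(\rho)\in(0,1]$ be the unique solution of
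\[
k\rho+s\mu(k)=a(\rho).
\]
It is smooth in $(s,\rho)$ and linear in $\rho$ near $0$. So $\{v=k_s(\rho)e_q\}$ is a smooth Lagrangian disk for $\omega+s\Theta$. Let $L_s$ and $L'_s$ be its images under $j$ and $j'$. They have a common boundary $\Lambda_s$. We have $L_0=L$ and $L'_0=L'$. Since $a\le1<\mu(\epsilon)$, we have $k_1<\epsilon$, and therefore $L_1=L'_1$.

It remains to hold the boundary fixed. Choose a compactly supported isotopy $g_s$ of $E$ with $g_s(\Lambda)=\Lambda_s$. We require that on $\partial E$ it be supported in the chart and act by radial diffeomorphisms of the $v$-plane. We claim that $g_s^*(\omega+s\Theta)$ is positive on $\xi$.

In the chart $\omega|_{\partial E}=dq\wedge dP$, so
\[
\alpha\wedge g_s^*\omega=\frac{\partial(P\circ g_s)}{\partial P}\,\alpha\wedge d\alpha .
\]
The coefficient is positive, because a radial diffeomorphism has positive definite derivative. Moreover, $g_s^*\Theta|_{\partial E}$ is again a nonnegative form pulled back from the $v$-plane. It is nonnegative on $\xi$, because the circles $\{v=\text{const}\}$ are positively transverse. This proves the claim.

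Let $s$ run from $0$ to $1$ and back. The forms $g_s^*(\omega+s\Theta)$ make up a tame deformation ending at $\omega$. Use the Lagrangian disks $g_s^{-1}(L_s)$ on the first half and $g_s^{-1}(L'_s)$ on the second. Lemma \ref{lem:moser}(1) completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ham}}

By \S\ref{subsec:smoothproof}, the fillings in our collection give at most $N(m,c)$ types. Suppose that $L$ and $L'$ are unions of disks giving the same type. By Propositions \ref{prop:symp} and \ref{prop:disk}, their completions are Hamiltonian isotopic in $\widehat E$, with compact support.

The negative Liouville flow carries this isotopy into the interior of $E$. It also moves $L$ and $L'$ through Lagrangian disks in $E$ with fixed conical boundary. So $L$ and $L'$ are Lagrangian isotopic in $E$ relative to a neighborhood of $\Lambda$. By \S\ref{subsec:model}, the same holds in the original $\R^4$. A compactly supported isotopy of Lagrangian planes is Hamiltonian, since $H^1_c(\R^2)=0$. \qed

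\section{Deciding Lagrangian sliceness}\label{sec:algo}

We need two published results.
\begin{itemize}
\item A transverse link which bounds a symplectic surface in $(B^4,\omega_{\st})$ is transversely isotopic to the closure of a quasipositive braid \cite{BO}.
\item A smoothly slice Legendrian knot with $\tb=-1$ whose transverse pushoff is quasipositive bounds a Lagrangian disk \cite[Corollary 2.10]{MT}.
\end{itemize}

\subsection{The algorithm}

Convert the given front to a plat by Legendrian Reidemeister moves. If $\tb(\Lambda)\ne-1$, answer no. Otherwise list the finitely many possible types with $m-1$ branch points, requiring the two strands at each crossing to have heights in the order prescribed by $\Lambda$. For each type, do the following.
\begin{enumerate}
\item Start with the braid of the tangle formed by the left cusps.
\item At the next event, use the current braid and the prescribed order of heights to construct the only possible two-sheeted tangle, as in the proof of Lemma \ref{lem:twostrand}. Discard the type if the heights do not permit such a tangle, or if a prescribed branch point is not at a height with two strands.
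\item Compare the braid of this tangle with the current braid, using the solution of the word problem in the braid group. If they differ, discard the type.
\item Pass through the event, by exchanging the $z$-coordinates of the two crossing strands or by inserting the half twist of the branch point. Record the new braid, and return to (2) until no events remain.
\item Accept the type if the final braid is that of the tangle formed by the right cusps.
\end{enumerate}
Answer yes if and only if some type is accepted.

\begin{proof}[Proof of Theorem \ref{thm:algo}]
Suppose that $\Lambda$ bounds a Lagrangian disk. Then $\tb(\Lambda)=-1$, and Theorem \ref{thm:precise} gives a two-sheeted surface with $m-1$ branch points. Its type is accepted, by Lemma \ref{lem:twostrand}.

Conversely, suppose that a type is accepted. By Lemma \ref{lem:tangles}, the tangles at consecutive events can be joined by paths of monotone tangles. This produces a braided surface $\Sigma$ with $\chi(\Sigma)=1$. It has no closed components, since its projection to $\R^2$ is open on the interior. So it is a disk, and $\Lambda$ is smoothly slice.

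Choose a path $\Psi_t$ in $\cG$, starting at the identity, with $\Psi_1(T)=\partial\Sigma$. Take $\sigma$ as in the proof of Proposition \ref{prop:symp}. The path $\omega+t\sigma$, followed by $\Psi_t^*(\omega+\sigma)$, is a tame deformation whose last form is positive on $\Psi_1^{-1}(\Sigma)$. By Lemma \ref{lem:moser}(2) and \S\ref{subsec:model}, the knot $T$ bounds a symplectic disk in $B^4$. The two results above now show that $\Lambda$ bounds a Lagrangian disk.
\end{proof}

\subsection{Questions}

The bound $N(m,c)$ is crude, since many types describe the same surface. Each slice of a two-sheeted surface pairs up the strands of the front, much as a normal ruling does. This suggests a sharper statement.

\begin{question}
Is the number of smooth isotopy classes of fillings of $\Lambda$ at most the number of oriented normal rulings of a front of $\Lambda$?
\end{question}

Our proof has two limitations. It needs an orientation in order to form the pushoff, and Proposition \ref{prop:disk} is special to disks. We therefore leave the following open.

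\begin{question}
Does Theorem \ref{thm:smooth} hold for nonorientable exact fillings? Does a Legendrian knot have only finitely many fillings up to isotopy through Lagrangian surfaces which are not required to be exact?
\end{question}

\begin{thebibliography}{BEHWZ}

\bibitem[Ab]{Ab} C. Abbas, \emph{An introduction to compactness results in symplectic field theory}, Springer, 2014.

\bibitem[BVHM]{BVHM} R. \.{I}. Baykur and J. Van Horn-Morris, \emph{Fillings of genus-1 open books and 4-braids}, Int. Math. Res. Not. (2018), 1329--1346.

\bibitem[BO]{BO} M. Boileau and S. Orevkov, \emph{Quasi-positivit\'e d'une courbe analytique dans une boule pseudo-convexe}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{332} (2001), 825--830.

\bibitem[BEHWZ]{BEHWZ} F. Bourgeois, Y. Eliashberg, H. Hofer, K. Wysocki, and E. Zehnder, \emph{Compactness results in symplectic field theory}, Geom. Topol. \textbf{7} (2003), 799--888.

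\bibitem[BRW]{BRW} J. Breen, A. Roy, and L. Wang, \emph{Nearly Lefschetz fibrations, Stein structures, and regular Lagrangians}, arXiv:2610.08440.

\bibitem[BZ]{BZ} J. Breen and A. Zupan, \emph{Derivative links in contact topology}, arXiv:2609.30182.

\bibitem[CGHS]{CGHS} C. Cao, N. Gallup, K. Hayden, and J. M. Sabloff, \emph{Topologically distinct Lagrangian and symplectic fillings}, Math. Res. Lett. \textbf{21} (2014), 85--99.

\bibitem[CG]{CG} R. Casals and H. Gao, \emph{Infinitely many Lagrangian fillings}, Ann. of Math. (2) \textbf{195} (2022), 207--249.

\bibitem[Ch]{Ch} B. Chantraine, \emph{Lagrangian concordance of Legendrian knots}, Algebr. Geom. Topol. \textbf{10} (2010), 63--85.

\bibitem[CET]{CET} J. Conway, J. B. Etnyre, and B. Tosun, \emph{Symplectic fillings, contact surgeries, and Lagrangian disks}, Int. Math. Res. Not. (2021), 6020--6050.

\bibitem[DGI]{DGI} G. Dimitroglou Rizell, E. Goodman, and A. Ivrii, \emph{Lagrangian isotopy of tori in $S^2\times S^2$ and $\C P^2$}, Geom. Funct. Anal. \textbf{26} (2016), 1297--1358.

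\bibitem[EL]{EL} T. Ekholm and Y. Lekili, \emph{Duality between Lagrangian and Legendrian invariants}, Geom. Topol. \textbf{27} (2023), 2049--2179.

\bibitem[El90]{El90} Y. Eliashberg, \emph{Filling by holomorphic discs and its applications}, Geometry of low-dimensional manifolds 2, London Math. Soc. Lecture Note Ser. 151, 1990, 45--67.

\bibitem[El91]{El91} Y. Eliashberg, \emph{On symplectic manifolds with some contact properties}, J. Differential Geom. \textbf{33} (1991), 233--238.

\bibitem[El95]{El95} Y. Eliashberg, \emph{Topology of $2$-knots in $\R^4$ and symplectic geometry}, The Floer memorial volume, Progr. Math. 133, 1995, 335--353.

\bibitem[EGL]{EGL} Y. Eliashberg, S. Ganatra, and O. Lazarev, \emph{Flexible Lagrangians}, Int. Math. Res. Not. (2020), 2408--2435.

\bibitem[EP]{EP} Y. Eliashberg and L. Polterovich, \emph{Local Lagrangian $2$-knots are trivial}, Ann. of Math. (2) \textbf{144} (1996), 61--76.

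\bibitem[GZ]{GZ} H. Geiges and K. Zehmisch, \emph{Eliashberg's proof of Cerf's theorem}, J. Topol. Anal. \textbf{2} (2010), 543--579.

\bibitem[Gr]{Gr} M. Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. \textbf{82} (1985), 307--347.

\bibitem[Hi]{Hi} R. Hind, \emph{Lagrangian spheres in $S^2\times S^2$}, Geom. Funct. Anal. \textbf{14} (2004), 303--318.

\bibitem[HLS]{HLS} H. Hofer, V. Lizan, and J.-C. Sikorav, \emph{On genericity for holomorphic curves in four-dimensional almost-complex manifolds}, J. Geom. Anal. \textbf{7} (1997), 149--159.

\bibitem[LT]{LT} Y. Li and M. Tange, \emph{Smoothly non-isotopic Lagrangian disk fillings of Legendrian knots}, Geom. Dedicata \textbf{213} (2021), 211--225.

\bibitem[MT]{MT} T. E. Mark and B. Tosun, \emph{Fillable contact structures from positive surgery}, Trans. Amer. Math. Soc. Ser. B \textbf{11} (2024).

\bibitem[MS]{MS} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, second ed., Amer. Math. Soc., 2012.

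\bibitem[Ru]{Ru} L. Rudolph, \emph{Braided surfaces and Seifert ribbons for closed braids}, Comment. Math. Helv. \textbf{58} (1983), 1--37.

\bibitem[Tho]{Tho} B. Thomson, \emph{The Legendrian Hopf link has exactly two Lagrangian fillings}, preprint, 2025.

\bibitem[Thu]{Thu} W. P. Thurston, \emph{Some simple examples of symplectic manifolds}, Proc. Amer. Math. Soc. \textbf{55} (1976), 467--468.

\end{thebibliography}

\end{document}
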